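# Analytic Fourier Integral Operators beyond the Bolker Condition and the Light Ray Transform

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that an analytic Fourier integral operator (FIO) can determine the analytic wavefront set of its input where the Bolker condition and ellipticity fail. If the complexified left projection is finite, it suffices that the complex set where they fail contains no involutive subvariety. For overdetermined operators this covers generic degeneracies of any order, at which the corresponding smooth statement can be false. The phase may be complex. The same method shows that the light ray transform on an analytic Lorentzian manifold without conjugate points determines lightlike analytic singularities.

*2020 MSC:* 35S30, 35A18, 35A20, 44A12.

## 1. Introduction

Let $T$ be an analytic FIO from an $n$-dimensional space $X$ to an $N$-dimensional space $Z$, with canonical relation $\Lambda$ and projections $\pi_L\colon\Lambda\to T^*Z$, $\pi_R\colon\Lambda\to T^*X$. Since [BQ87], uniqueness proofs in analytic integral geometry have rested on a converse to the inclusion $\mathrm{WF}_a(Tf)\subset\Lambda\circ\mathrm{WF}_a(f)$.

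For canonical graphs the converse goes back to [SKK73]. Mazzucchelli, Salo and Tzou [MST23] proved it for double fibration transforms. Busch [Bu25] extended it to elliptic classical FIOs with real phase, under further conditions on the phase. Hitrik and Sjöstrand [HS26] approach it through overdetermined FBI transforms; see also the survey [JR26]. These results assume the Bolker condition of [Gu85]: the data covector has a single preimage under $\pi_L$, and $d\pi_L$ is injective there.

We replace this by a condition on the complex set $E$ of data covectors over which the Bolker condition or ellipticity fails. The result [Bu25, Cor. 3.2] is contained in the case $E=\emptyset$. Our theorem goes further in these respects:

- Both parts of the Bolker condition may fail, even at every real point above the covector to be recovered.
- The amplitude may vanish, and it need not be classical.
- The phase may have non-negative imaginary part.
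- The immersion and unique frequency conditions ph2 and ph4 of [Bu25] are not needed.

The proof measures the growth of a Banach space valued FBI transform, in the spirit of Sjöstrand's weighted spaces [Sj82]. An argument modelled on the Hautus observability test [Ha69] confines the gradient of the growth rate to $E$. A version of Bony's theorem on Poisson brackets [Hö90, Cor. 8.5.10] then produces an involutive subvariety of $E$. The model for this conclusion is the involutivity theorem for characteristic varieties [SKK73], although we do not use microdifferential operators.

### 1.1. Outline of Results

The terms below are defined in Section 2.

**Theorem (Theorem 3.1, Corollary 3.2).** *Let $T$ be finite over $\rho\in T^*Z\setminus0$. If $E$ contains no involutive germ at $\rho$, then for all $f\in\mathcal E'(X)$*
$$\rho\in\mathrm{WF}_a(Tf)\iff\rho\in\Lambda\circ\mathrm{WF}_a(f).$$
*This holds in particular if $\pi_L^{-1}(E)$ meets the relevant complex fibres of $\pi_R$ in dimension less than $N-n$.*

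In Section 3.6 we show that the bound $N-n$ is sharp and that injectivity of $\pi_L$ alone is not enough. We also show that for $N>n$ the hypothesis is generic among Radon transforms with any prescribed finite jet.

In Section 4 we treat a case in which $\pi_L$ is not finite.

**Theorem (Theorem 4.1).** *If the light ray transform of $f$ is analytic near a null geodesic $\gamma$ without conjugate points, then $\mathrm{WF}_a(f)$ contains no lightlike covector conormal to $\gamma$.*

We do not obtain a necessary and sufficient condition for an individual operator. Such a condition would in particular characterize microlocal analytic hypoellipticity of pseudodifferential operators. We also leave open whether finiteness can be dropped from Theorem 3.1 in general.

## 2. Analytic FIO

Let $Z\subset\mathbb R^N$ and $X\subset\mathbb R^n$ be open, and write $\mathbf x=(z,x)$. For complex vectors, $v^2=v\cdot v$ is bilinear.

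### 2.1. Amplitudes and Phases

A *phase* is a real-analytic function $\varphi(\mathbf x,\theta)$ on $Z\times X\times(\mathbb R^m\setminus0)$, homogeneous of degree one in $\theta$, with $\operatorname{Im}\varphi\ge0$. We require that on $\Lambda=\{\varphi_\theta=0\}$ the differentials $d\varphi_{\theta_j}$ are independent over $\mathbb C$ and $\varphi_z\ne0$. Put
$$\pi_L=(z,\varphi_z),\qquad\pi_R=(x,-\varphi_x).$$
On $\Lambda$ we have $\varphi=0$, so $\operatorname{Im}\varphi$ is minimal there and both maps are real. Near a point of $\Lambda$, the complex zeros of $\varphi_\theta$ form a manifold $\Lambda^{\mathbb C}$ of dimension $N+n$. On it $\pi_L^*\sigma=\pi_R^*\sigma$, where $\sigma$ denotes the holomorphic symplectic forms.

As in [Bu25, §2.1], an *amplitude* of order $\mu$ is a symbol $a(\mathbf x,\theta)$ of order $\mu$, holomorphic in $\mathbf x$ in a complex neighborhood of $Z\times X$, such that locally uniformly there
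$$|\partial_\theta^\gamma a|\le C^{1+|\gamma|}\gamma!\,|\theta|^{\mu-|\gamma|}\qquad\text{for }|\theta|\ge R\max(1,|\gamma|).$$
It has the *principal part* $a_0$ near a point if $\lambda^{-\mu}a(\mathbf x,\lambda\theta)\to a_0(\mathbf x,\theta)$ near that point as $\lambda\to\infty$. The estimates make $a_0$ analytic. Finite realizations of classical amplitudes have principal parts.

Throughout, $T$ is the operator with kernel $K=\int e^{i\varphi}a\,d\theta$. Since $\varphi_z\neq0$ on $\Lambda$, its transpose maps $C_c^\infty(Z)$ continuously to $C^\infty(X)$, and $T$ acts on $\mathcal E'(X)$.

### 2.2. The Exceptional Set

**Definition 2.1.** We call $T$ *finite over* $\rho=(\hat z,\hat\zeta)$ if $\pi_L^{-1}(\rho)=\{c_1,\dots,c_k\}$ is finite and, for every $j$:

1. $c_j$ is isolated in the fibre of $\pi_L$ in $\Lambda^{\mathbb C}$;
2. $\kappa_j=(x_j,\xi_j):=\pi_R(c_j)$ has $\xi_j\ne0$;
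3. $a$ has a principal part $a_0$ near $c_j$.

Then $\pi_L$ is a finite holomorphic map from a union of neighborhoods of the $c_j$ in $\Lambda^{\mathbb C}$ to a complex neighborhood of $\rho$.

**Definition 2.2.** The *exceptional set* $E$ is the germ at $\rho$ of the set of complex $\rho'$ whose fibre under this map has at least two points, or contains a point where $d\pi_L$ is not injective or $a_0=0$.

By Nakayama's lemma, $E$ is the support of the sheaf $(\pi_L)_*\mathcal O_{\Lambda^{\mathbb C}}/\mathcal O\cdot a_0$. This sheaf is coherent by the finite mapping theorem [GR84], so $E$ is an analytic germ.

A nonempty analytic germ is *involutive* if its ideal is closed under Poisson brackets. Its tangent spaces at regular points are then coisotropic.

### 2.3. FBI Transforms of Oscillatory Integrals

For $u\in\mathcal E'(\mathbb R^D)$, $v\in\mathbb C^D$ and $\lambda\ge1$, put
$$\mathcal Bu(v)=\int e^{-\lambda(v-x)^2/2}u(x)\,dx,\qquad\Phi(v)=\tfrac12|\operatorname{Im}v|^2.$$
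If $A$ is a compact neighborhood of $\operatorname{supp}u$, then for some $M$
$$|\mathcal Bu(v)|\le C\lambda^M\langle v\rangle^Me^{\lambda\Phi(v)-\lambda\operatorname{dist}(\operatorname{Re}v,A)^2/2}.\tag{2.1}$$
We have $(x,\xi)\notin\mathrm{WF}_a(u)$ if and only if $\mathcal Bu=O(e^{\lambda(\Phi-\varepsilon)})$ near $x-i\xi$ for some $\varepsilon>0$; see [Sj82, §6] and [Ma02, Ch. 3].

We need a uniform version. Let $\Gamma$ be a closed conic set with compact base, disjoint from $\mathrm{WF}_a(u)$, and let $c>0$. Then
$$|\mathcal Bu(x-i\xi)|\le C\langle\xi\rangle^Me^{\lambda(\Phi-\varepsilon)},\qquad(x,\xi)\in\Gamma,\ |\xi|\ge c.\tag{2.2}$$
Indeed, [Hö90, Lem. 8.4.4] gives cut-offs $\chi_L$, equal to one near $x$, with $|\widehat{\chi_Lu}(\eta)|\le C(CL/|\eta|)^L$ near the direction $\xi$ and with a polynomial bound uniform in $L$ elsewhere. Take $L=\lfloor\delta\lambda\rfloor$ with $\delta$ small. Up to a power of $\lambda$, $e^{-\lambda\Phi}|\mathcal B(\chi_Lu)|$ is bounded by a Gaussian average of $|\widehat{\chi_Lu}|$ centered at $\lambda\xi$, which is exponentially small. The term $(1-\chi_L)u$ is covered by (2.1).

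The next lemma is proved in the Appendix.

**Lemma 2.3.** *Let $\eta_0\neq0$, $v_0=\mathbf x_0-i\eta_0$, and let $\chi\in C_c^\infty(Z\times X)$ equal one near $\mathbf x_0$. Suppose that $P_1,\dots,P_l$, $l\ge0$, are all the points of $\Lambda$ with $(\mathbf x,\varphi_{\mathbf x})=(\mathbf x_0,\eta_0)$, and that $a$ has a principal part near each. Then near $v_0$, with $\mu'=\mu+(m-N-n)/2$,*
$$\mathcal B(\chi K)(v)=\lambda^{\mu'}\sum_je^{\lambda\psi_j(v)}b_j(v;\lambda)+O(e^{\lambda(\Phi(v)-\varepsilon)}),$$
*where $\psi_j,b_j$ are holomorphic and:*

1. *the map $\mathbf x-i\varphi_{\mathbf x}$ on $\Lambda^{\mathbb C}$ has a holomorphic inverse $P_j(v)$ near $P_j$, and $\psi_j'(v)=i\varphi_{\mathbf x}(P_j(v))$;*
2. *$\operatorname{Re}\psi_j\le\Phi$, with equality at $v_0$;*
3. *$b_j\to b_j^0$ uniformly, and $b^0_j$ is $a_0(P_j(v))$ times a nonvanishing function.*

The case $l=0$ shows that $\mathrm{WF}_a(K)\subset\{(\mathbf x,\varphi_{\mathbf x}):\varphi_\theta=0\}$.

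## 3. Analytic Wavefront Transformed by a Finite Analytic FIO

**Theorem 3.1.** *Let $T$ be finite over $\rho$, and suppose that $E$ contains no involutive germ at $\rho$. Then for every $f\in\mathcal E'(X)$,*
$$\rho\notin\mathrm{WF}_a(Tf)\iff\kappa_1,\dots,\kappa_k\notin\mathrm{WF}_a(f).$$

**Corollary 3.2.** *Let $T$ be finite over $\rho$. The conclusion of Theorem 3.1 holds if, in $\Lambda^{\mathbb C}$,*
$$\dim_{c_j}\big(\pi_L^{-1}(E)\cap\pi_R^{-1}(\kappa_j)\big)<N-n\qquad\text{for all }j,\tag{3.1}$$
*where the empty germ has dimension $-\infty$.*

*Proof.* Suppose $E$ contains an involutive germ. Let $Y$ be one of its irreducible components, of dimension $d$. At a generic point $TY$ is coisotropic, so $\sigma|_{TY}$ has rank $2(d-N)$.

By finiteness, a $d$-dimensional irreducible germ $\tilde Y\subset\pi_L^{-1}(Y)$ at some $c_j$ maps onto $Y$, and it does so locally biholomorphically at generic points. Since $\pi_L^*\sigma=\pi_R^*\sigma$, the form $\sigma$ has rank $2(d-N)$ on $d\pi_R(T\tilde Y)$ at such points.

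A subspace of $\mathbb C^{2n}$ on which $\sigma$ has rank $2r$ has dimension at most $n+r$. Thus $\pi_R|_{\tilde Y}$ has generic rank at most $n+d-N$. By upper semicontinuity of the fibre dimension, its fibre through $c_j$ has dimension at least $N-n$. This contradicts (3.1). ∎

For $N=n$, condition (3.1) is the Bolker condition together with ellipticity. For $N>n$ it allows, for instance, any failure that is isolated in the complex fibre of $\pi_R$.

The microlocal Holmgren theorem [Hö90, Thm. 8.5.6'] now gives a support theorem.

**Theorem 3.3.** *Under the hypotheses of Theorem 3.1, suppose that $f$ vanishes near $x_j$ on one side of a $C^2$ hypersurface with conormal $\kappa_j$. If $Tf$ is analytic near $\hat z$, then $f=0$ near $x_j$.*

### 3.1. FBI Transform and Proof of Theorem 3.1

We use the coordinates $(w,\omega)=(z-i\zeta,i\zeta)$ on complex phase space, in which $\sigma$ is a constant multiple of $d\omega\wedge dw$. The point $\rho$ becomes $(w_0,\omega_0)$ with $\omega_0=2\partial\Phi(w_0)$.

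Put $y_j=x_j+i\xi_j$, and let $\psi_j(w,y)$, $b_j(w,y;\lambda)$ be the functions that Lemma 2.3 attaches to $c_j$ near $(w_0,y_j)$. By that lemma, $(w,y)$ are coordinates on $\Lambda^{\mathbb C}$ near $c_j$, and
$$\pi_L(w,y)=(w,\partial_w\psi_j(w,y)).\tag{3.2}$$
Let $U_j$ be the polydisc of a fixed small radius about $y_j$. By finiteness we may assume that $y_j$ is the only solution of $\partial_w\psi_j(w_0,\cdot)=\omega_0$ in $\overline{U_j}$.

With $dV$ the Lebesgue measure on $\mathbb C^n$, define
$$d\nu_\lambda(y)=2^{-n}(\lambda/\pi)^{3n/2}\,\mathcal Bf(\bar y)\,e^{-2\lambda\Phi(y)}\,dV(y).$$
The Plancherel formula for $\mathcal B$ [Ma02, §3.1] reads
$$\langle f,g\rangle=\int\mathcal Bg\,d\nu_\lambda,\qquad g\in\mathcal S(\mathbb R^n).\tag{3.3}$$

**Proposition 3.4.** *Let $\chi_1\in C_c^\infty(Z)$ equal one near $\hat z$. For $w$ near $w_0$,*
$$\mathcal B(\chi_1Tf)(w)=\lambda^{\mu'}\sum_j\int_{U_j}e^{\lambda\psi_j(w,y)}b_j(w,y;\lambda)\,d\nu_\lambda(y)+O(e^{\lambda(\Phi(w_0)-\varepsilon)}).$$

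The main step is stated abstractly, because we use it again in Section 4.

Let $U$ be a finite disjoint union of products of bounded convex open subsets of $\mathbb C$, and let $\mathcal H$ be the Banach space of bounded holomorphic functions on $U$. Let $W$ be a closed ball about $w_0$, and let $\psi,b^0$ be holomorphic near $W\times\overline U$. Given $\nu_\lambda\in\mathcal H^*$, define $M_\lambda(w)\in\mathcal H^*$ by
$$M_\lambda(w)(g)=\nu_\lambda\big(e^{\lambda\psi(w,\cdot)}g\big).$$

We call $(w,\omega)$ *regular* if the equation $\psi_w(w,y)=\omega$ satisfies one of the following:

- it has no solution in $\overline U$;
- it has exactly one solution in $\overline U$, which lies in $U$, and at which $\psi_{wy}$ is injective and $b^0\ne0$.

A *superjet* of a real function $\Theta$ is a point $(w,2\partial\phi(w))$, where $\phi\in C^2$ is real and $\Theta-\phi$ has a local maximum at $w$.

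**Proposition 3.5.** *Let $b_\lambda(w,\cdot)\in\mathcal H$ tend to $b^0$ uniformly on $W\times U$. Suppose that*
$$\limsup_{\lambda\to\infty}\lambda^{-1}\log\|M_\lambda(w_0)\|=\Theta_0\in\mathbb R,\qquad M_\lambda(w)\big(b_\lambda(w,\cdot)\big)=O(e^{\lambda(\Theta_0-\varepsilon)})\ \text{ on }W.$$
*Then along some sequence, $\lambda^{-1}\log\|M_\lambda\|$ converges uniformly on $W$ to a plurisubharmonic function $\Theta$ with $\Theta(w_0)=\Theta_0$. Over a neighborhood of $w_0$, no superjet of $\Theta$ is regular.*

**Proposition 3.6.** *Let $(w_0,\omega_0)$ be a superjet of a continuous function $\Theta$. The smallest analytic germ at $(w_0,\omega_0)$ containing all nearby superjets is involutive.*

**Lemma 3.7.** *Let $\psi$ be holomorphic near $\overline{U_j}$ and satisfy $\operatorname{Re}\psi\le\Phi$, with equality at $y_j$. Suppose that for some $\delta>0$,*
$$\Big|\int_{U_j}e^{\lambda\psi}g\,d\nu_\lambda\Big|\le Ce^{-\delta\lambda}\sup|g|$$
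*for all bounded holomorphic $g$ on $U_j$. Then $\kappa_j\notin\mathrm{WF}_a(f)$.*

*Proof of Theorem 3.1.* If no $\kappa_j$ lies in $\mathrm{WF}_a(f)$, choose the $U_j$ so small that $e^{\lambda\Phi}\nu_\lambda$ is exponentially small on them. Proposition 3.4 then gives $\rho\notin\mathrm{WF}_a(Tf)$.

Conversely, let $\rho\notin\mathrm{WF}_a(Tf)$. Let $U$ be the disjoint union of the $U_j$, with $\psi=\psi_j$ and $b_\lambda=b_j$ on $U_j$, and let $\nu_\lambda$ act by integration over each $U_j$. By (2.1) and Lemma 2.3(2),
$$\|M_\lambda(w)\|\le C\lambda^Ce^{\lambda\Phi(w)}.$$
By Proposition 3.4, $M_\lambda(w)(b_\lambda)=O(e^{\lambda(\Phi(w_0)-\varepsilon)})$ near $w_0$ for some $\varepsilon>0$.

Suppose that $\limsup\lambda^{-1}\log\|M_\lambda(w_0)\|=\Phi(w_0)$. Proposition 3.5 gives a function $\Theta\le\Phi$ with equality at $w_0$, so $(w_0,\omega_0)$ is a superjet of $\Theta$.

For $(w,\omega)$ near $(w_0,\omega_0)$, all solutions of $\psi_w=\omega$ in $\overline U$ are close to the $y_j$. By (3.2) and Lemma 2.3(3), the non-regular points near $(w_0,\omega_0)$ are therefore exactly those of $E$. So all nearby superjets lie in $E$, and Proposition 3.6 gives an involutive germ in $E$. This contradicts the hypothesis.

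Hence $\|M_\lambda(w_0)\|=O(e^{\lambda(\Phi(w_0)-\delta)})$ for some $\delta>0$. Apply Lemma 3.7 to $\psi_j(w_0,\cdot)-\Phi(w_0)$ for each $j$. ∎

### 3.2. An Expression for the Kernel

*Proof of Proposition 3.4.* Let $X_0\subset X$ be a compact neighborhood of $\operatorname{supp}f$ and of the $x_j$, and let $\chi_2\in C_c^\infty(X)$ equal one near $X_0$. Put $K_0=\chi_1\chi_2K$ and
$$g_w=\chi_2\,{}^tT\big(\chi_1e^{-\lambda(w-\cdot)^2/2}\big).$$
Then (3.3) gives
$$\mathcal B(\chi_1Tf)(w)=\langle f,g_w\rangle=\int\mathcal BK_0(w,y)\,d\nu_\lambda(y).$$

Write $y=x+i\xi$ and $\tilde K=|\mathcal BK_0(w,y)|e^{-\lambda(\Phi(w)+\Phi(y))}$. Each derivative of $g_w$ is $O(\lambda^Ce^{\lambda\Phi(w)})$. Integration by parts therefore gives, for all $M$,
$$\tilde K\le C_M\lambda^{C_M}\langle\xi\rangle^{-M}.\tag{3.4}$$
By (3.4) and (2.1) for $f$, the region $x\notin X_0$ contributes $O(e^{\lambda(\Phi(w)-\varepsilon)})$.

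Next consider the covectors $(\hat z,x;\hat\zeta,-\xi)$ with $x\in X_0$ and $y\notin\bigcup U_j$. None lies in $\mathrm{WF}_a(K)$. Neither do their limiting directions as $|\xi|\to\infty$, because $\varphi_z\ne0$ on $\Lambda$. By compactness in the cosphere bundle, (2.2) gives $\tilde K\le C\langle\xi\rangle^{M_0}e^{-\varepsilon\lambda}$ on this region, for $w$ near $w_0$. The geometric mean of this bound and (3.4) shows that this region is negligible too.

On the remaining polydiscs, insert Lemma 2.3. ∎

### 3.3. The Growth Rate

*Proof of Proposition 3.5.* The functional $M_\lambda(w')$ is obtained from $M_\lambda(w)$ by multiplication with $e^{\lambda(\psi(w',\cdot)-\psi(w,\cdot))}$. Hence the functions $\Theta_\lambda=\lambda^{-1}\log\|M_\lambda\|$ are uniformly Lipschitz whenever $\nu_\lambda\neq0$. They are plurisubharmonic because $M_\lambda$ is holomorphic. The Arzelà–Ascoli theorem gives $\Theta$. We work along the resulting sequence, on a neighborhood of $w_0$ where $\Theta>\Theta_0-\varepsilon/2$.

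Suppose that $(w_1,\omega_1)$ is a regular superjet, with test function $\phi$. Put $p_i=\partial_{w_i}\psi(w_1,\cdot)-\omega_{1,i}$. We claim that every $g\in\mathcal H$ can be written as
$$g=\sum_ip_ig_i+c\,b^0(w_1,\cdot),\qquad\sum_i\|g_i\|+|c|\le C\|g\|.\tag{3.5}$$

The closure of each component of $U$ is convex, so it has a basis of Stein neighborhoods and Cartan's Theorem B applies. If the $p_i$ have no common zero on it, then $1=\sum h_ip_i$ with $h_i$ holomorphic near it.

If they have the common zero $y^*$, regularity says that they generate the ideal sheaf of $y^*$. Then $y_l-y_l^*=\sum_ih_{li}p_i$, again with coefficients holomorphic near the closure. Take $c=g(y^*)/b^0(w_1,y^*)$. Dividing in one variable at a time, we obtain $g-cb^0=\sum(y_l-y_l^*)\tilde g_l$ with $\|\tilde g_l\|\le C\|g\|$. This proves (3.5).

After adding $|w-w_1|^2$ to $\phi$, the maximum at $w_1$ is strict. So $\Theta_\lambda-\phi$ attains its maximum over a fixed small ball at points $w_\lambda\to w_1$. Put $\omega_\lambda=2\partial\phi(w_\lambda)$ and $m_\lambda=\|M_\lambda(w_\lambda)\|$. Taylor's formula for $\phi$ gives
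$$\|e^{-\lambda\omega_\lambda\cdot h}M_\lambda(w_\lambda+h)\|\le Cm_\lambda,\qquad|h|\le\lambda^{-1/2}.$$
Cauchy's estimate for the derivative at $h=0$ yields
$$\big|M_\lambda(w_\lambda)\big((\partial_{w_i}\psi(w_\lambda,\cdot)-\omega_{\lambda,i})g\big)\big|\le C\lambda^{-1/2}m_\lambda\|g\|.$$
Therefore $|M_\lambda(w_\lambda)(p_ig)|\le o(1)m_\lambda\|g\|$.

Since $m_\lambda\ge e^{\lambda(\Theta_0-\varepsilon/2)}$ for large $\lambda$, the hypothesis also gives $M_\lambda(w_\lambda)(b^0(w_1,\cdot))=o(m_\lambda)$. Now (3.5) implies $m_\lambda=o(m_\lambda)$, a contradiction. ∎

### 3.4. Poisson Brackets

*Proof of Proposition 3.6.* Let $F_1,F_2$ be holomorphic and vanish at all superjets near $(w_0,\omega_0)$. We must show that $\{F_1,F_2\}$ vanishes at every such superjet $(w_1,\omega_1)$.

For $A$ large, put $p_1=w_1-\bar\omega_1/(2A)$. Then $w_1$ is the only maximum point of $\Theta(w)-A|w-p_1|^2$ on a small closed ball about $w_1$. For $p$ near $p_1$, let $w(p)$ be any maximum point of $\Theta(w)-A|w-p|^2$ on that ball. The points
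$$J(p)=\big(w(p),\,2A\,\overline{(w(p)-p)}\big)$$
are superjets, and $J(p)\to(w_1,\omega_1)$ as $p\to p_1$.

The vector $2Aw(p)$ is a subgradient at $p$ of the convex function
$$p\mapsto\max_w\big(\Theta(w)-A|w|^2+2A\operatorname{Re}(w\cdot\bar p)\big).$$
By Alexandrov's theorem [RW98, Thms. 13.2, 13.51], every selection of subgradients of a convex function is differentiable almost everywhere, with symmetric derivative. So for almost every $p$, the map $w(\cdot)$ has a symmetric real derivative $S$ at $p$.

In the real coordinates $(w,\bar\omega)$, the derivative of $J$ is $(S,2A(S-1))$. It is injective, and its range $\mathfrak l$ is Lagrangian for $\operatorname{Re}(d\omega\wedge dw)$. Since $F_i\circ J=0$, both $dF_i$ vanish on $\mathfrak l$.

The holomorphic Hamilton vector $H_{F_1}$ is thus orthogonal to $\mathfrak l$ for this real symplectic form, so it lies in $\mathfrak l$. Hence $dF_2(H_{F_1})=0$ at $J(p)$. Let $p\to p_1$. ∎

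### 3.5. Return to the Wavefront Set

*Proof of Lemma 3.7.* Put $\beta_v(y)=-(y-\bar v)^2/4-\Phi(v)$, so that
$$\operatorname{Re}\beta_v(y)=\Phi(y)-|y-v|^2/4.$$
After adding an imaginary constant to $\psi$, we have $\psi-\beta_{y_j}=O(|y-y_j|^2)$. Define
$$h_t=(1-t)\psi+t\beta_{y_j},\qquad G(t,v)=\int_{U_j}e^{\lambda(h_t+\beta_v-\beta_{y_j})}\,d\nu_\lambda.$$
If $t_0>0$ is small, the hypothesis gives
$$|G(t,v)|\le Ce^{\lambda(-\delta/2+C|v-y_j|)},\qquad|t|\le2t_0.$$

For real $t\in[t_0,1]$ we have $\operatorname{Re}h_t\le\Phi-t_0|y-y_j|^2/4$. As $\partial_th_t=O(|y-y_j|^2)$, the inequality $\operatorname{Re}h_t\le\Phi$ holds on $U_j$ for all $t$ in a complex neighborhood of $[t_0,1]$. There $|G|\le C\lambda^Ce^{C\lambda|v-y_j|}$ by (2.1). The two-constants theorem in $t$ shows that $G(1,v)$ is exponentially small for $v$ near $y_j$.

Finally, (3.3) with $g(x)=e^{-\lambda(\bar v-x)^2/2}$ gives
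$$e^{-\lambda\Phi(v)}\mathcal Bf(\bar v)=(\pi/\lambda)^{n/2}\int_{\mathbb C^n}e^{\lambda\beta_v}\,d\nu_\lambda.$$
For $v$ near $y_j$, the last integral differs from $G(1,v)$ by an exponentially small term. Thus $\kappa_j\notin\mathrm{WF}_a(f)$. ∎

### 3.6. Scope and Sharpness

For a real-analytic function $h(z',x')$ with $z'\in\mathbb R^{N-1}$ and $x'\in\mathbb R^{n-1}$, consider the Radon transform
$$T_hf(z)=\int f\big(x',z_N-h(z',x')\big)\,dx'.$$
Its phase is $\theta(z_N-x_n-h)$ and its amplitude is constant. On $\Lambda$ we have $\zeta=\theta(-h_{z'},1)$ and $\xi=\theta(h_{x'},1)$.

**Proposition 3.8.** *Let $N>n\ge2$, let $h$ be analytic near $0$, and let $r\ge2$. For almost every real polynomial $q$ whose monomials have degrees between $r$ and $r+3$, the following holds. The operator $T_{h+q}$, restricted to small $z'$ and $x'$, satisfies the hypotheses of Corollary 3.2 at the points with $z'=0$, $x'=0$.*

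*Proof.* Put $\tilde h=h+q$. On a fixed complex neighborhood of $0$, consider three systems:

- (a) $\tilde h_{z'}(0,x')=\tilde h_{z'}(0,0)$, with $x'\ne0$;
- (b) $\tilde h_{x'}(z',0)=\tilde h_{x'}(0,0)$ and $\tilde h_{z'x'}(z',0)e=0$, with $z'\ne0$ and $[e]\in\mathbb{CP}^{n-2}$;
- (c) $\tilde h_{x'}(z',0)=\tilde h_{x'}(0,0)$ and $\tilde h_{z'}(z',x')=\tilde h_{z'}(z',0)$, with $z'\neq0$ and $x'\ne0$.

The number of equations exceeds the number of unknowns by $N-n$, $1$ and $0$, respectively.

Complex polynomials $q$ of the stated kind have zero 1-jet at the origin. They realize arbitrary 2-jets at a nonzero point, and arbitrary 1-jets at two distinct nonzero points. To see this, multiply a cubic by the $r$-th power of a linear form. So each system is submersive in $q$.

Project each solution manifold to the space of $q$. The critical values of a holomorphic map lie in countably many complex submanifolds of positive codimension, which meet the real polynomials in a null set. Hence for almost every real $q$, (a) and (b) have no solutions and (c) has at most countably many.

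The absence of solutions to (a) gives finiteness. By (b) and (c), the germ in (3.1) is countable, so its dimension is at most $0<N-n$. ∎

**Example 3.9 (recovery that fails in the smooth category).** Let $N=3$, $n=2$ and
$$h=x_1(z_1^2+z_2^2)+x_1^2z_1,\qquad\rho=(0,dz_3),\qquad\kappa=(0,dx_2).$$
Here $\pi_L$ is a cross cap and $\pi_R$ is a submersion with folds. These singularity types also occur in marine seismic imaging [FG08].

Since $h_{z'}=(2x_1z_1+x_1^2,\,2x_1z_2)$, the operator is finite over $\rho$, and $\pi_L^{-1}(E)\subset\{z_2=0\}$. The complex fibre $\pi_R^{-1}(\kappa)$ is the curve $z_1^2+z_2^2=0$, which meets $\{z_2=0\}$ only at the origin. Corollary 3.2 gives
$$\rho\in\mathrm{WF}_a(T_hf)\iff\kappa\in\mathrm{WF}_a(f).$$
Yet there is only one real point of $\Lambda$ above $\kappa$, and $d\pi_L$ is not injective there.

The smooth statement is false. Take $\chi\in C_c^\infty(\mathbb R^2)$ with $\int\chi\ne0$, put $\lambda_l=2^l$, and let
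$$f=\sum_{l\ge l_0}\lambda_l^{-1}\chi(\sqrt{\lambda_l}\,x)\,e^{i\lambda_l(x_2-x_1/l)}.$$
This function is smooth away from $0$, and $\hat f(\lambda_l(-1/l,1))\sim\lambda_l^{-2}\int\chi$. Hence $\kappa\in\mathrm{WF}(f)$.

On the other hand $h_{x_1}\ge-x_1^2$, so $h_{x_1}+1/l\ge1/(2l)$ on the support of the $l$-th term if $l_0$ is large. Each integration by parts in $x_1$ gains a factor $O(l^2\lambda_l^{-1/2})$. Therefore $T_hf\in C^\infty$.

**Example 3.10 (injectivity is not enough).** Let $N=n=2$ and $h=z_1x_1^3$. Then $T_h$ is elliptic and finite over $(0,dz_2)$, and $\pi_L$ is injective on the real set $\Lambda$. However, $T_h$ annihilates $\delta'(x_1)\delta(x_2)$.

**Example 3.11 (the bound in (3.1) is sharp).** Let $N\ge n$, and let $X$ consist of two disjoint balls about $0$ and $e$. For $z'\in\mathbb R^n$ near $0$ and $z''\in\mathbb R^{N-n}$, put
$$Tf(z',z'')=f(z')-f(z'+e).$$
This operator is elliptic and finite, and the dimension in (3.1) equals $N-n$. It annihilates $\delta_0+\delta_e$.

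## 4. The Light Ray Transform

Let $(\mathcal M,g)$ be an analytic Lorentzian manifold of dimension $1+d\ge3$. Let $\gamma\colon[0,1]\to\mathcal M$ be an injective null geodesic on which no point is conjugate to $\gamma(0)$. Let $f\in\mathcal E'(\mathcal M)$ vanish near $\gamma(0)$ and $\gamma(1)$. Denote by $\mathcal Lf$ its integrals over the null geodesic segments near $\gamma$, taken with an analytic nowhere vanishing weight.

Spacelike analytic singularities conormal to $\gamma$ are recovered in [St17] and [MST23], and timelike singularities are invisible [LOSU20]. As noted in [MST23, §1.3], the Bolker condition excludes the lightlike case. For lightlike singularities in the smooth setting, see [Wa21].

**Theorem 4.1.** *If $\mathcal Lf$ is analytic near $\gamma$, then $(\gamma(\tau),\pm\dot\gamma(\tau)^\flat)\notin\mathrm{WF}_a(f)$ for all $\tau$.*

The relevant fibre of $\pi_L$ is the whole ray, so Theorem 3.1 does not apply. We use Proposition 3.5 with test functions chosen to avoid $\partial U$. The final appeal to subharmonicity is in the spirit of Kashiwara's watermelon theorem [Sj82, §8].

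### 4.1. A Family of Rays

**Lemma 4.2.** *Near a subsegment of $\gamma$ containing $\gamma\cap\operatorname{supp}f$ there are analytic coordinates $x=(t,x')$, $x'=(s,q)\in\mathbb R\times\mathbb R^{d-1}$, with these properties. The subsegment is $\{|t|\le\ell,\ x'=0\}$, on it $ds$ is parallel to $\dot\gamma^\flat$, and $f$ is supported in $|t|<\ell$. Moreover, for $\alpha\in\mathbb R$ near $0$ there is an analytic map $\Pi(x,\alpha)\in\mathbb R^d$ whose level sets in $x$ are null geodesics, with*
$$\Pi(x,0)=x',\qquad\Pi_1(x,\alpha)=s+\alpha^2t+O(\alpha^3).\tag{4.1}$$

*Proof.* Take the light cones with vertices on an analytic timelike curve through $\gamma(0)$. Let $s$ label the vertex, $q$ the direction, and $\tau$ the affine parameter. As there are no conjugate points, $(\tau,s,q)$ are coordinates near $\gamma([\tau_0,1])$ for any $\tau_0>0$. By the Gauss lemma we may normalize $\tau$ so that $\nabla s=\partial_\tau$. Choose $\tau_0$ so small that $f$ vanishes near $\gamma([0,\tau_0])$.

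Solve $g(\nabla S,\nabla S)=0$ by characteristics, with $S=s+\alpha q_1$ on $\{\tau=\tau_0\}$ and $S(\cdot,0)=s$. Let $\Pi(x,\alpha)$ be the $(s,q)$-coordinates of the point where the characteristic through $x$ meets $\{\tau=\tau_0\}$.

Both $S$ and $S_\alpha$ are constant along characteristics. Hence
$$\Pi_1=S-\alpha S_\alpha=s-\tfrac12\alpha^2S_{\alpha\alpha}(x,0)+O(\alpha^3).$$
Differentiating the eikonal equation twice at $\alpha=0$ gives $\partial_\tau S_{\alpha\alpha}=-g(\nabla q_1,\nabla q_1)$. This is nonzero, because $\nabla q_1$ is orthogonal to the null vector $\nabla s$ and not parallel to it.

So $t=-\frac12S_{\alpha\alpha}(x,0)$ can replace $\tau$ as a coordinate. To center the segment, subtract a constant $t_*$ from $t$ and subtract $t_*\alpha^2$ from $\Pi_1$. ∎

Let $R(z',\alpha)$ be the value of $\mathcal Lf$ on the ray $\{\Pi(\cdot,\alpha)=z'\}$. It is analytic near $0$. For test functions $G$ supported near $0$, a change of variables gives
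$$\int R(z',\alpha)G(z')\,dz'=\big\langle f,\,b(\alpha,\cdot)\,G(\Pi(\cdot,\alpha))\big\rangle\tag{4.2}$$
with $b$ analytic and nowhere zero.

### 4.2. Proof of Theorem 4.1

**1. Preparations.** Choose a convex neighborhood $U_0\subset\mathbb C$ of $[-\ell,\ell]$ and a polydisc $U'\subset\mathbb C^d$ about $0$. We take them so small that, with $U=U_0\times U'$, the functions $\Pi$ and $b\neq0$ are holomorphic near $\overline U$ for small complex $\alpha$.

Fix $\delta>0$ so that the closed ellipse $Q$ with real semi-axis $\ell+\delta$ and imaginary semi-axis $\delta$ lies in $U_0$. Let $\epsilon>0$ be small. The constants $C$ in steps 2 and 3 do not depend on $\epsilon$.

For $w=(w',\alpha)\in\mathbb C^d\times\mathbb C$, put
$$\psi(w,x)=-i\Pi_1+w'\cdot\Pi-\tfrac\epsilon2\Pi^2.$$
Let $\chi(x')$ be a cut-off with small support, equal to one near $0$. Define $M_\lambda(w)$ as in Section 3.1, with $\nu_\lambda=\chi f\in\mathcal H^*$.

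Apply (4.2) to $G=\chi(z')e^{\lambda(-iz'_1+w'\cdot z'-\epsilon z'^2/2)}$. Since $R$ is analytic, the left side is exponentially small for small $w'$ and small real $\alpha$. Replacing $\chi(\Pi)$ by $\chi(x')$ on the right side makes an exponentially small error. Thus $M_\lambda(w)(b)$ is exponentially small for such $w$.

For complex $w$ it is $O(\lambda^Ce^{C\lambda|w|})$. By the two-constants theorem in $\alpha$, it is exponentially small on a complex ball about $w=0$.

We claim that $\|M_\lambda(0)\|$ is exponentially small. If not, Proposition 3.5 applies with $\Theta_0=0$. It gives a plurisubharmonic function $\Theta$ with $\Theta(0)=0$ and with no regular superjet over a ball $|w|\le r$. We may take $r\ll\epsilon$.

**2. Test functions.** For real $x$ we have $\operatorname{Im}\Pi=O(|\alpha|)$ and $\operatorname{Im}\Pi_1=t\operatorname{Im}\alpha^2+O(|\alpha|^3)$. Completing the square in $\operatorname{Re}\Pi$ bounds $\operatorname{Re}\psi$ near the support of $\chi f$, and gives
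$$\Theta(w)\le\ell\,|\operatorname{Im}\alpha^2|+|w'|^2/\epsilon+C\epsilon|\alpha|^2.\tag{4.3}$$
For $c>0$, define
$$H(\eta)=\big((\ell+\delta)^2(\operatorname{Im}\eta)^2+\delta^2(\operatorname{Re}\eta)^2+c^2\big)^{1/2},\qquad\phi_\pm(w)=\frac2\epsilon|w'|^2+H(\alpha^2\pm c).$$
We have $2\partial H\in-iQ$. Also $H(\eta)\ge\ell|\operatorname{Im}\eta|+\delta'|\eta|$ for some $\delta'>0$ depending only on $Q$ and $\ell$.

By (4.3),
$$\Theta-\phi_\pm\le-|w'|^2/\epsilon-\delta'|\alpha|^2/2+O(c),$$
while $(\Theta-\phi_\pm)(0)=O(c)$. So for small $c$, the maximum of $\Theta-\phi_\pm$ over $|w|\le r$ is attained at an interior point $w=(w',\alpha)$.

Compare the value there with the value at $0$. Using (4.3) and the Lipschitz bound for $H$, we get $|w'|\le C\sqrt\epsilon\,|\alpha|$. The corresponding superjet $(w;\omega',\omega_\alpha)$ therefore satisfies
$$|\omega'|=4|w'|/\epsilon\le C|\alpha|/\sqrt\epsilon,\qquad\omega_\alpha=-2i\alpha t'\ \text{ for some }t'\in Q.$$

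**3. The maximum is at the origin.** Suppose $\alpha\ne0$. The equation $\psi_{w'}=\omega'$ is $\Pi(x,\alpha)=\omega'$. For each $t\in\overline{U_0}$ it has a unique solution $x'(t)\in\overline{U'}$. This solution is interior, nondegenerate and holomorphic in $t$. Along it, by (4.1),
$$\psi_\alpha=-i\partial_\alpha\Pi_1+(w'-\epsilon\omega')\cdot\partial_\alpha\Pi=-2i\alpha\big(t+O(\sqrt\epsilon)\big).$$
For small $\epsilon$, Rouché's theorem shows that $\psi_\alpha=\omega_\alpha$ has exactly one solution $t\in\overline{U_0}$, which is interior and simple. So the superjet is regular, which is impossible. Hence $\alpha=0$, and then $w'=0$.

**4. Conclusion.** For both signs we now have $\Theta(0,\alpha)\le H(\alpha^2\pm c)-H(c)$ for $|\alpha|\le r$. With $c_1=\delta^2c/H(c)>0$, this gives
$$\Theta(0,\alpha)\le-c_1|\operatorname{Re}\alpha^2|+O(|\alpha|^4).$$
The mean of $\Theta(0,\cdot)$ over a small circle is then negative. This contradicts subharmonicity and $\Theta(0)=0$, and proves the claim.

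Apply $M_\lambda(0)$ to $e^{\lambda(v\cdot x-\epsilon'(t-t_1)^2/2)}$, where $|t_1|<\ell$ and both $\epsilon'>0$ and $v\in\mathbb C^{1+d}$ are small. We find that
$$\big\langle\chi f,\ e^{\lambda(-is+v\cdot x-\epsilon x'^2/2-\epsilon'(t-t_1)^2/2)}\big\rangle$$
is exponentially small, uniformly in $v$. After rescaling the axes, this is the FBI criterion for $((t_1,0),ds)\notin\mathrm{WF}_a(f)$. For $-ds$, apply the result to $\bar f$ and the conjugate weight. ∎

## Appendix. Analytic Stationary Phase

*Proof of Lemma 2.3.* The argument follows the pattern of [Sj82, §2] and [Bu25, §3]. Write $P=(\mathbf x,\theta)$ and $G(P;v)=i\varphi(P)-(v-\mathbf x)^2/2$. Then
$$\mathcal B(\chi K)(v)=\lambda^m\int e^{\lambda G}\chi(\mathbf x)\,a(\mathbf x,\lambda\theta)\,dP,$$
and $\operatorname{Re}G\le\Phi(v)$ for real $P$.

**1. Critical points.** We have $G_P=0$ exactly when $\varphi_\theta=0$ and $v=\mathbf x-i\varphi_{\mathbf x}$. Suppose $G''(P_j)u=0$ for $u=(u_{\mathbf x},u_\theta)$. Then
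$$0=\operatorname{Re}(\bar u\cdot G''u)=-\bar u\cdot(\operatorname{Im}\varphi'')u-|u_{\mathbf x}|^2.$$
Since $\operatorname{Im}\varphi''(P_j)\ge0$, we get $u_{\mathbf x}=0$. The independence of the $d\varphi_{\theta_i}$ then gives $u_\theta=0$.

So $P_j$ is nondegenerate and continues to a critical point $P_j(v)$. Its critical value $\psi_j(v)$ satisfies (1), and $\psi_j(v_0)=\Phi(v_0)$.

**2. Localization.** Put $L=\lfloor\delta\lambda\rfloor$. We use cut-offs with fixed supports and with $|\partial^\alpha g|\le(CL)^{|\alpha|}$ for $|\alpha|\le L+1$ [Hö90, Thm. 1.4.2]. Choose such $g_j(\theta)$ equal to one near the frequency of $P_j$. Then choose $g_0(\mathbf x)$ equal to one near $\mathbf x_0$, with sufficiently small support. The term with $1-g_0$ is negligible by (2.1).

On the support of $g_0(1-\sum g_j)$, for $v$ near $v_0$,
$$|G_{\mathbf x}|+|\theta||G_\theta|\ge c\langle\theta\rangle,\qquad\text{and}\quad|G_{\mathbf x}|\ge c\ \text{ for }|\theta|\le c.$$
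Separate the region of small $\theta$ with one more cut-off, and integrate by parts $L$ times, in $\mathbf x$ alone on that region. The standard estimate for powers of a first order operator with analytic coefficients (see [Bu25, §2.3]) gives a factor $(CL/\lambda\langle\theta\rangle)^L$. For small $\delta$, this part is $O(e^{\lambda(\Phi-\varepsilon)})$.

**3. A holomorphic amplitude.** On the support of $g=g_0g_j$, replace $\lambda^{-\mu}a(\mathbf x,\lambda\theta)$ by its Taylor polynomial $A_\lambda$ of degree $L$ at $P_j$. If the support and $\delta$ are small, the amplitude estimates bound the error by $C2^{-L}$. They also bound $A_\lambda$ uniformly on a fixed complex neighborhood of the support. By Vitali's theorem, $A_\lambda\to a_0$ locally uniformly there.

**4. Contour deformation.** Put $G_0=G(\cdot;v_0)$ and $P^t=P-t\,\overline{G_0'(P)}$. For real $P$ near $P_j$ and $0\le t\le t_0$,
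$$\operatorname{Re}G_0(P^t)\le\Phi(v_0)-ct|P-P_j|^2.$$
Extend $g$ along this homotopy by
$$\tilde g=\sum_{|\alpha|<L}\partial^\alpha g(P)\,(P^t-P)^\alpha/\alpha!.$$
In Stokes' formula only derivatives of $g$ of order $L$ survive. They contribute $O(L(Ct_0)^{L-1})e^{\lambda(\Phi(v_0)+C|v-v_0|)}$, which is negligible for small $t_0$ and $v$ near $v_0$.

On the final contour, $|\tilde g|\le e^{CL}$, and $\tilde g=1$ on a fixed piece $\Gamma_j$ around $P_j$. For small $\delta$, only $\Gamma_j$ contributes.

**5. Stationary phase.** On $\Gamma_j$ the real part of $G_0$ decreases quadratically away from the nondegenerate critical point. So analytic stationary phase [Sj82, Thm. 2.8] gives, uniformly for $v$ near $v_0$,
$$\int_{\Gamma_j}e^{\lambda G}A_\lambda\,dP=\lambda^{-(N+n+m)/2}e^{\lambda\psi_j(v)}\big(e_j(v)A_\lambda(P_j(v))+O(\lambda^{-1})\big)$$
with $e_j\neq0$. Let $b_j$ be the expression in parentheses. It is holomorphic in $v$ and satisfies (3).

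Finally, apply steps 4 and 5 with $A_\lambda=1$. The original integral over real $P$ is then $O(e^{\lambda\Phi(v)})$, which forces $\operatorname{Re}\psi_j\le\Phi$. This proves (2). ∎

## Bibliography

[BQ87] J. Boman, E. T. Quinto, *Support theorems for real-analytic Radon transforms*, Duke Math. J. 55 (1987).

[Bu25] L. Busch, *Analytic Fourier integral operators and a problem from seismic inversion*, arXiv:2505.08472.

[FG08] R. Felea, A. Greenleaf, *An FIO calculus for marine seismic imaging: folds and cross caps*, Comm. Partial Differential Equations 33 (2008).

[GR84] H. Grauert, R. Remmert, *Coherent Analytic Sheaves*, Springer, 1984.

[Gu85] V. Guillemin, *On some results of Gelfand in integral geometry*, Proc. Sympos. Pure Math. 43 (1985).

[Ha69] M. L. J. Hautus, *Controllability and observability conditions of linear autonomous systems*, Indag. Math. 31 (1969).

[HS26] M. Hitrik, J. Sjöstrand, *The Bolker condition and overdetermined FBI transforms*, arXiv:2611.25224.

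[Hö90] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, 2nd ed., Springer, 1990.

[JR26] S. R. Jathar, J. Railo, *Double fibration transforms: geometry and microlocal analysis*, arXiv:2611.01760.

[LOSU20] M. Lassas, L. Oksanen, P. Stefanov, G. Uhlmann, *The light ray transform on Lorentzian manifolds*, Comm. Math. Phys. 377 (2020).

[Ma02] A. Martinez, *An Introduction to Semiclassical and Microlocal Analysis*, Springer, 2002.

[MST23] M. Mazzucchelli, M. Salo, L. Tzou, *A general support theorem for analytic double fibration transforms*, arXiv:2306.05906.

[RW98] R. T. Rockafellar, R. J.-B. Wets, *Variational Analysis*, Springer, 1998.

[SKK73] M. Sato, T. Kawai, M. Kashiwara, *Microfunctions and pseudo-differential equations*, Lecture Notes in Math. 287, Springer, 1973.

[Sj82] J. Sjöstrand, *Singularités analytiques microlocales*, Astérisque 95 (1982).

[St17] P. Stefanov, *Support theorems for the light ray transform on analytic Lorentzian manifolds*, Proc. Amer. Math. Soc. 145 (2017).

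[Wa21] Y. Wang, *Microlocal analysis of the light ray transform on globally hyperbolic Lorentzian manifolds*, arXiv:2104.08576.
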